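\documentclass{amsart}
\usepackage{mathptmx}
\usepackage{amssymb,enumerate,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\Ass{\operatorname{Ass}}
\def\coker{\operatorname{coker}}
\def\depth{\operatorname{depth}}
\def\height{\operatorname{ht}}
\def\rad{\operatorname{rad}}
\def\Spec{\operatorname{Spec}}
\def\Tor{\operatorname{Tor}}
\def\Lotimes{\otimes^{\mathrm{L}}}
\def\RGamma{\mathrm{R}\Gamma}

\def\bsb{{\boldsymbol{b}}}
\def\bsf{{\boldsymbol{f}}}
\def\bsg{{\boldsymbol{g}}}
\def\bsx{{\boldsymbol{x}}}
\def\bsy{{\boldsymbol{y}}}

\def\fraka{\mathfrak{a}}
\def\frakb{\mathfrak{b}}
\def\frakc{\mathfrak{c}}
\def\frakm{\mathfrak{m}}
\def\frakp{\mathfrak{p}}
\def\frakq{\mathfrak{q}}
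\def\frakr{\mathfrak{r}}

\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}

\def\calD{\mathcal{D}}
\def\calF{\mathcal{F}}
\def\calJ{\mathcal{J}}
\def\calO{\mathcal{O}}

\def\phi{\varphi}
\def\to{\longrightarrow}

\begin{document}
\title[Local cohomology and monomial ramification]{Local cohomology modules of a regular ring with monomial ramification have finitely many associated primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a regular ring and $\fraka$ an ideal. We prove that $H^k_\fraka(R)$ has finitely many associated primes if $R$ contains a field and, more generally, if at each closed point of mixed characteristic $p$, the integer $p$ is \'etale locally a monomial in regular parameters. This proves Lyubeznik's conjecture for all locally unramified regular rings, with no assumption of excellence, finite dimension, or $F$-finiteness, and also for ramified rings with semistable reduction. For arbitrary regular rings, where the conjecture is false, we prove that it holds after inverting one positive integer.
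\end{abstract}
\maketitle

\section{Introduction}

Huneke~\cite[Problem~4]{Hu} raised the question of whether a local cohomology module of a Noetherian ring can have infinitely many associated primes. Examples of Singh~\cite{Si}, Katzman~\cite{Ka}, and Singh and Swanson~\cite{SS} show that it can, and Bhatt and Ma~\cite{BM} have found examples with infinitely many minimal primes. All of these rings are singular. For regular rings, Lyubeznik~\cite[Remark~3.7]{Ly1} proposed:

\begin{conjecture}
\label{conjecture}
The set $\Ass H^k_\fraka(R)$ is finite for every regular ring $R$, ideal $\fraka$, and integer~$k$.
\end{conjecture}

This is known in prime characteristic~\cite{HS}, for local rings and affine algebras over a field of characteristic zero~\cite{Ly1}, and for unramified local rings of mixed characteristic~\cite{Ly3}; over any regular local ring of mixed characteristic $p$, only finitely many associated primes avoid $p$~\cite{Nu}. Bhatt, Blickle, Lyubeznik, Singh, and Zhang~\cite{BBLSZ} proved the conjecture for smooth $\ZZ$-algebras; see also~\cite{CS}. The result closest to ours is in a preprint of Murayama~\cite{Mu}: the conjecture holds if $R$ is excellent, has finite dimension, and $R/pR$ is regular and $F$-finite for each prime integer $p$. In the other direction, Ma~\cite{Ma} has recently disproved Conjecture~\ref{conjecture} with a ramified regular local ring, in which the integer $2$ is a sum of three monomials in regular parameters, up to sign.

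It remains to ask whether ramification is the only obstruction, and how much ramification can be allowed. Say that a regular local ring of mixed characteristic $p$ has \emph{monomial ramification} if its strict henselization has a regular system of parameters $x_1,\dots,x_d$ with
\[
p\ =\ x_1^{a_1}\cdots x_r^{a_r}
\]
for some $r\le d$ and positive integers $a_i$. The unramified case is $p=x_1$. The condition also holds when $p=ux_1^{a_1}\cdots x_r^{a_r}$ with $u$ a unit and some $a_i$ prime to $p$, since $u$ then acquires an $a_i$-th root; this includes the semistable case $p=ux_1\cdots x_r$.

\begin{theorem}
\label{theorem:main}
Let $R$ be a regular ring, $\fraka$ an ideal, and $k$ a nonnegative integer.
\begin{enumerate}[\quad\rm(1)]
\item Suppose that for each maximal ideal $\frakm$, the ring $R_\frakm$ contains a field or has monomial ramification. Then $\Ass H^k_\fraka(R)$ is finite. In particular, this holds if $R$ contains a field, or if $R/pR$ is regular for each prime integer $p$.

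\item With no hypothesis on $R$ beyond regularity, there is a positive integer $n$ such that $\Ass H^k_\fraka(R[1/n])$ is finite. In particular, $H^k_\fraka(R)$ has nonzero $p$-torsion for only finitely many prime integers $p$.
\end{enumerate}
\end{theorem}

Regular rings are Noetherian, but need not be excellent or of finite dimension. Ma's example shows that a monomial cannot be replaced by a trinomial in~(1), and that one cannot always take $n=1$ in~(2). We do not settle the general case of $p=ux_1^{a_1}\cdots x_r^{a_r}$ with $u$ an arbitrary unit and every $a_i$ divisible by $p$.

As in~\cite{Mu}, we use Popescu's theorem to approximate by smooth algebras. Finiteness of associated primes does not pass to direct limits; Murayama overcomes this using the finite length of perverse sheaves, which is where excellence and finite dimension enter his argument. We use instead a semicontinuity property of flat dimension, called stability below, and prove that it does pass to the limit. The tools are developed in \S\ref{section:tools}, and Theorem~\ref{theorem:main} is proved in \S\ref{section:proof}; the theorem of~\cite{BBLSZ} is one of the inputs. In \S\ref{section:dedekind} we replace $\ZZ$ by a Dedekind domain.

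\section{Flat dimension, differential operators, and Frobenius}
\label{section:tools}

\subsection{Stability}

The unit ideal has infinite height by convention. Let $R$ be a regular ring, $\frakq$ a prime ideal with residue field $\kappa(\frakq)$, and $M$ an $R$-module or a complex with bounded cohomology. Set
\[
t(\frakq,M)\ =\ \max\big(\{0\}\cup\{i\mid\Tor_i^R(\kappa(\frakq),M)\neq0\}\big)\,.
\]
These Tor modules are computed by the Koszul complex on a regular system of parameters of $R_\frakq$. For a module $M$, not necessarily finitely generated, it follows that
\begin{equation}
\label{eq:depth}
t(\frakq,M)\ =\ \max\{0,\ \height\frakq-\depth M_\frakq\}\,,
\end{equation}
where $\depth M_\frakq=\inf\{i\mid H^i_\frakq(M)_\frakq\neq0\}$. Thus $t(\frakq,M)\le\height\frakq$, and a prime of positive height is associated to $M$ precisely when equality holds.

If $\phi\colon S\to R$ is a homomorphism of regular rings and $M$ is an $S$-module, then
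\begin{equation}
\label{eq:base}
t(\frakq,\,R\Lotimes_SM)\ =\ t(\phi^{-1}(\frakq),\,M)\,,
\end{equation}
and likewise for complexes. We need two consequences of the spectral sequence from the modules $\Tor_i^R(\kappa(\frakq),H^j(M))$ to $\Tor^R_{i-j}(\kappa(\frakq),M)$. First, if $j$ is least with $H^j(M)_\frakq\neq0$, then
\begin{equation}
\label{eq:corner}
\frakq\in\Ass H^j(M)\quad\text{implies}\quad t(\frakq,M)\ \ge\ \height\frakq-j\,.
\end{equation}
Second, for an ideal $\frakb\subseteq\frakq$ one has
\begin{equation}
\label{eq:local}
t(\frakq,M)\ =\ t(\frakq,\RGamma_\frakb M)\ \le\ \max\big(\{0\}\cup\{t(\frakq,H^j_\frakb(M))-j\mid H^j_\frakb(M)_\frakq\neq0\}\big)\,.
\end{equation}

An assertion holds for \emph{general} $\frakq\in V(\frakp)$ if it holds on a nonempty open subset of $V(\frakp)$. We say that $M$ is \emph{stable} at a prime $\frakp$ if
\[
t(\frakq,M)\ \le\ t(\frakp,M)\qquad\text{for general }\frakq\in V(\frakp)\,.
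\]
For a module $M$ and $j\ge1$, let $\frakc_j(M)$ be the intersection of the primes $\frakq$ with $t(\frakq,M)\ge j$. These ideals increase with $j$, and equal $R$ when $j>\dim R$.

\begin{lemma}
\label{lemma:localize}
If a module $M$ is stable at each prime contained in $\frakp$, then $\frakc_j(M)R_\frakp=\frakc_j(M_\frakp)$.
\end{lemma}

\begin{proof}
The inclusion $\subseteq$ is clear. Let $\frakq\subseteq\frakp$ be a minimal prime of $\frakc_j(M)$. The set of primes where $t(-,M)\ge j$ is dense in $V(\frakc_j(M))$, so it meets the component $V(\frakq)$ in a dense subset. Stability gives $t(\frakq,M)\ge j$. Hence $\frakc_j(M_\frakp)$ is contained in each minimal prime of the radical ideal $\frakc_j(M)R_\frakp$.
\end{proof}

The next lemma is a variant of the acyclicity lemma of Peskine and Szpiro~\cite{PS}.

\begin{lemma}
\label{lemma:acyclic}
Let $\phi\colon S\to R$ be a homomorphism of regular rings, where $\dim S$ is finite. Let $M$ be an $S$-module with $\height\frakc_j(M)R\ge j$ for all $j\ge1$. Then $\Tor_i^S(R,M)=0$ for $i>0$,
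\[
t(\frakq,\,R\otimes_SM)\ =\ t(\phi^{-1}(\frakq),\,M)\qquad\text{for all }\frakq\in\Spec R\,,
\]
and $R\otimes_SM$ has finitely many associated primes.
\end{lemma}

\begin{proof}
The hypothesis and~\eqref{eq:base} give $t(\frakq,R\Lotimes_SM)\le\height\frakq$ for each $\frakq$. If $i>0$ were the greatest integer with $\Tor_i^S(R,M)\neq0$, an associated prime of this module would contradict~\eqref{eq:corner}. This proves the vanishing, and the equality follows from~\eqref{eq:base}. An associated prime of $R\otimes_SM$ of height $j\ge1$ therefore contains $\frakc_j(M)R$, and so is minimal over it. Only finitely many of these ideals are proper.
\end{proof}

Call an $R$-module $M$ \emph{dominated} if there is a finitely generated module $G$ such that $t(\frakq,M)\le t(\frakq,G)$ for all $\frakq$. Extensions and direct summands of dominated modules are dominated. For $M$ and $G$ as above, $\Ass M\subseteq\Ass G\cup\Ass R$, so $M$ has finitely many associated primes and closed support. Moreover, the projective dimension of $G_\frakq$ is upper semicontinuous in $\frakq$, so $t(\frakq,M)\le\height\frakp$ for general $\frakq\in V(\frakp)$.

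\begin{lemma}
\label{lemma:dominated}
Let $M$ be a bounded complex of $R$-modules, and $\frakp$ a prime such that each $H^j_\frakp(M)$ is dominated. Then $M$ is stable at $\frakp$.
\end{lemma}

\begin{proof}
Only finitely many $H^j_\frakp(M)$ are nonzero, and their supports are closed. For general $\frakq\in V(\frakp)$, the indices that occur in~\eqref{eq:local} with $\frakb=\frakp$ are thus those with $H^j_\frakp(M)_\frakp\neq0$. If there are none, then $t(\frakq,M)=0$. Otherwise let $j$ be the least one. For general $\frakq$ we get
\[
t(\frakq,M)\ \le\ \max\{0,\ \height\frakp-j\}\ \le\ t(\frakp,M)\,,
\]
where the second inequality is~\eqref{eq:corner} for the complex $\RGamma_\frakp M$.
\end{proof}

\subsection{Cokernels in the \v Cech complex}

Fix the integer $k$ for the rest of the paper. For a finite sequence $\bsf$ in a ring $R$, let $C^\bullet(\bsf;R)$ and $K^\bullet(\bsf;R)$ be the \v Cech and Koszul complexes, and set
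\[
N(\bsf;R)\ =\ \coker\big(C^{k-1}(\bsf;R)\to C^k(\bsf;R)\big)\,.
\]
Define the finitely generated module $G(\bsf;R)$ in the same way from $K^\bullet(\bsf;R)$. Unlike cohomology, these cokernels commute with arbitrary base change. If $R$ is Noetherian and $\bsf$ generates $\fraka$, the exact sequence $0\to H^k_\fraka(R)\to N(\bsf;R)\to C^{k+1}(\bsf;R)$ gives
\begin{equation}
\label{eq:ass}
\Ass H^k_\fraka(R)\ \subseteq\ \Ass N(\bsf;R)\ \subseteq\ \Ass H^k_\fraka(R)\cup\Ass R\,.
\end{equation}

Suppose $R$ is regular of prime characteristic $p$, and let $F$ denote base change along the Frobenius map, which is flat. By~\eqref{eq:base}, one has $t(\frakq,F(M))=t(\frakq,M)$. As $C^\bullet(\bsf;R)$ is the direct limit of the complexes $K^\bullet(\bsf^{p^e};R)$, the module $N(\bsf;R)$ is a direct limit of the modules $F^e(G(\bsf;R))$; compare~\cite{HS} and~\cite[Proposition~1.11]{Ly2}. Therefore
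\begin{equation}
\label{eq:frobenius}
t(\frakq,N(\bsf;R))\ \le\ t(\frakq,G(\bsf;R))\qquad\text{for all }\frakq\,.
\end{equation}

\subsection{Differential operators}

For a $B$-algebra $S$, set $P^m_{S/B}=(S\otimes_BS)/\Delta^{m+1}$, where $\Delta$ is the kernel of multiplication. This ring represents the $B$-linear differential operators of order at most $m$. If $S$ is a localization of a smooth $B$-algebra, then $\Delta$ is finitely generated and $P^m_{S/B}$ is flat over $S$ via either factor. If $S\to S'$ is \'etale, then $P^m_{S'/B}\cong S'\otimes_SP^m_{S/B}$, so differential operators on $S$ extend uniquely to $S'$. For these facts, see~\cite[\S\S16--17]{Gr}.

The following lemma drives our approximation argument. It rests on the familiar principle that the pullback of a $\calD$-module does not change under a nilpotent perturbation of the map.

\begin{lemma}
\label{lemma:key}
Let $B\to(S,\frakm)\to R$ be local homomorphisms of regular local rings, with $S$ a localization of a smooth $B$-algebra. Let $N=N(\bsf;S)$ for a sequence $\bsf$ in $S$. Let $\bsx=x_1,\dots,x_c$ be a regular sequence in $R$ that begins with the image of a regular system of parameters $\bsb$ of $B$. Assume that $\frakm R\subseteq\bsx R$, and that $\Tor_i^S(R,N)$ is supported on $V(\bsx)$ for each $i>0$. Then
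\[
t(\frakq,\,R\otimes_SN)\ \le\ c\qquad\text{for all }\frakq\in V(\bsx)\,.
\]
\end{lemma}

\begin{proof}
Set $R_n=R/(x_1^n,\dots,x_c^n)$. We first show that each $\Tor_i^S(R_n,N)$ has flat dimension at most $c$ over $R$.

Let $\kappa=S/\frakm$. Lifting to $S$ a transcendence basis of $\kappa$ over $B/\bsb B$ gives a local homomorphism $B'\to S$, where $B'$ is a polynomial ring over $B$ localized at the prime generated by $\bsb$. Then $\bsb$ is a regular system of parameters of $B'$, and $\kappa$ is finite over the residue field $\kappa_0$ of $B'$. Let $\bsy$ lift a system of parameters of $S/\bsb S$, write $\bsb^n$ for the sequence of $n$-th powers, and put
\[
\Lambda\ =\ B'/(\bsb^n)\,,\qquad S_n\ =\ S/(\bsb^n,\bsy)\,.
\]
The sequence $\bsb$ is regular on $S/(\bsy)$, and on the quotient of $R$ by the $n$-th powers of the remaining $x_i$. By the local flatness criterion these two rings are flat over $B'$, so $S_n$ and $R_n$ are flat over $\Lambda$. The Artinian ring $S_n$ is finite over $\Lambda$, and hence free.

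In $R_n\otimes_\Lambda S_n$, the ideal generated by $\bsx\otimes1$ and $1\otimes\frakm$ is nilpotent. Since $R/\bsx R$ is a $\kappa$-algebra, the quotient by this ideal is
\[
(R/\bsx R)\otimes_{\kappa_0}\kappa\ =\ (R/\bsx R)\otimes_\kappa(\kappa\otimes_{\kappa_0}\kappa)\,.
\]
The Artinian ring $\kappa\otimes_{\kappa_0}\kappa$ has a local factor in which all elements $z\otimes1-1\otimes z$ are nilpotent. Lifting its idempotent gives a nonzero direct factor $E$ of $R_n\otimes_\Lambda S_n$. The ring $E$ is finite free over $R_n$ and flat over $S_n$, and the two $B$-algebra maps
\[
S\to R_n\to E\qquad\text{and}\qquad S\to S_n\to E
\]
agree modulo nilpotent elements. Together they define a map $P=P^m_{S/B}\to E$ for some $m$.

Both maps $S\to P$ are flat. The two base changes of $N$ to $P$ are isomorphic, because $\bsf\otimes1$ and $1\otimes\bsf$ differ by nilpotent elements and so define the same \v Cech complex. Applying $\Tor_i^P(E,-)$ gives an isomorphism of $E$-modules
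\[
E\otimes_{R_n}\Tor_i^S(R_n,N)\ \cong\ E\otimes_{S_n}\Tor_i^S(S_n,N)\,.
\]
The right side has a finite filtration whose factors are direct sums of copies of $E\otimes_{S_n}\kappa$. This last module is a direct summand of $(R_n/\bsb R_n)\otimes_{\kappa_0}\kappa$, which has projective dimension $c$ over $R$. The left side is a direct sum of a positive number of copies of $\Tor_i^S(R_n,N)$, so we have the asserted bound.

Taking the direct limit over $n$, each $\Tor_i^S(H^c_\bsx(R),N)$ has flat dimension at most $c$ over $R$. Now consider the exact triangle
\[
Y\to R\Lotimes_SN\to R\otimes_SN\to Y[1]\,.
\]
The cohomology of $Y$ lies in negative degrees and is supported on $V(\bsx)$, so $H^j_\bsx(Y)=H^j(Y)=0$ for $j\ge0$. Hence
\[
H^j_\bsx(R\otimes_SN)\ \cong\ H^j_\bsx(R\Lotimes_SN)\ \cong\ \Tor^S_{c-j}(H^c_\bsx(R),N)\qquad\text{for }j\ge0\,.
\]
The lemma now follows from~\eqref{eq:local}.
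\end{proof}

\subsection{Homogeneous subquotients}
\label{subsection:homogeneous}

Let $\FF$ be a finite field of characteristic $p$, and $A$ a domain \'etale over $\FF[y_1,\dots,y_n]$, with fraction field $K$. For each $q=p^e$, the monomials $y^b$ with $b\in\{0,\dots,q-1\}^n$ form a basis of $A$, and of each localization of $A$, over its subring of $q$-th powers. Thus each $v\in K^{\oplus m}$ has a unique expression
\[
v\ =\ \sum_b y^b\,v_b^{[q]}\qquad\text{with }v_b\in K^{\oplus m}\,,
\]
where $[q]$ denotes the coordinatewise $q$-th power. This defines a $(\ZZ/q\ZZ)^n$-grading; we call the summands the \emph{$q$-components} of $v$.

An $A$-submodule of $K^{\oplus m}$ is \emph{homogeneous} if it lies in $A_g^{\oplus m}$ for some nonzero $g\in A$, and is graded for every $q$. A \emph{homogeneous subquotient} is a module $L/L'$ with $L'\subseteq L$ homogeneous. Homogeneous subquotients are closed under finite direct sums, and under kernels and cokernels of $A$-linear maps that preserve all the gradings. They are also closed under localization at an element $h$, since for $h\neq0$ multiplication by $h^{-q}$ commutes with taking $q$-components.

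The degree estimate in the next proof goes back to Anderson~\cite{Anderson}; see also~\cite{ABL} and~\cite{Bl}. The use of a finite list of Frobenius summands is modeled on work on rings of finite $F$-representation type~\cite{TT,HN}.

\begin{lemma}
\label{lemma:homogeneous}
Every homogeneous subquotient is dominated.
\end{lemma}

\begin{proof}
Fix algebra generators $w_1,\dots,w_s$ of $A$ over $\FF$, and let $\deg h$ be the least degree of a polynomial in the $w_i$ that equals $h$. For $q=p$, the maps $h\mapsto h_b$ are additive and satisfy $(u^ph)_b=uh_b$. Hence $\deg h_b\le(\deg h)/p+C$, where $C\ge0$ bounds the degrees of the elements $(w^\beta)_b$ with $\beta\in\{0,\dots,p-1\}^s$. By iteration, for every $q$ one has
\[
\deg h_b\ \le\ (\deg h)/q+2C\,.
\]

Let $L'\subseteq L\subseteq A_g^{\oplus m}$ be homogeneous. For $h\in A$ and $q\ge\max\{i,\deg h\}$, we have
\[
(h/g^i)_b\ =\ (hg^{q-i})_b/g\,,
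\]
and the numerator has degree at most $\deg g+2C+1$. As $\FF$ is finite, only finitely many elements satisfy this bound. So there is a finite set $\Sigma\subseteq K^{\oplus m}$ such that, for each $v\in A_g^{\oplus m}$ and all sufficiently large $q$, every $v_b$ lies in $\Sigma$. Let $\calJ$ be the finite set of $A$-modules generated by subsets of
\[
\big\{y^\epsilon\sigma\mid\sigma\in\Sigma,\ \epsilon\in\{0,1\}^n\big\}\,,
\]
and let $G$ be the direct sum of the modules $J/J'$, for $J'\subseteq J$ in $\calJ$.

Take finite sets $\Phi\subseteq L$ and $\Phi'\subseteq\Phi\cap L'$, and take $q=p^e$ so large that $v_b\in\Sigma$ for all $v\in\Phi$ and all $b$. Let $L_1$ and $L_1'$ be the $A$-modules generated by the $q$-components of the elements of $\Phi$ and $\Phi'$ respectively. By homogeneity, $\Phi\subseteq L_1\subseteq L$ and $\Phi'\subseteq L_1'\subseteq L'$. Thus $L/L'$ is a direct limit of modules of the form $L_1/L_1'$, and it suffices to show that $t(\frakq,L_1/L_1')\le t(\frakq,G)$ for all $\frakq$.

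For $d\in\{0,\dots,q-1\}^n$, the degree $d$ part of $L_1$ is spanned over the $q$-th powers of $A$ by the elements
\[
y^{b'}y^bv_b^{[q]}\ =\ y^d\,(y^\epsilon v_b)^{[q]}\,,
\]
where $v\in\Phi$, and $b,b'\in\{0,\dots,q-1\}^n$ satisfy $b+b'=d+q\epsilon$; necessarily $\epsilon\in\{0,1\}^n$. This part therefore equals $\{y^dz^{[q]}\mid z\in J_d\}$ for some $J_d\in\calJ$. The same holds for $L'_1$, with some $J_d'\subseteq J_d$ in $\calJ$. Restricting scalars along the $e$-th Frobenius iterate, we obtain
\[
F^e_*(L_1/L_1')\ \cong\ \bigoplus_dJ_d/J_d'\,.
\]
Since $F^e_*$ commutes with localization and local cohomology, it does not change $t(\frakq,-)$, by~\eqref{eq:depth}. This gives the required inequality.
\end{proof}

\section{The main theorem}
\label{section:proof}

Theorem~\ref{theorem:main} is contained in the following statement, since an open subset of $\Spec R$ that contains every maximal ideal is all of $\Spec R$.

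\begin{theorem}
\label{theorem:local}
Let $R$ be a regular ring, and $\fraka$ the ideal generated by a sequence $\bsf$.
\begin{enumerate}[\quad\rm(1)]
\item The module $N(\bsf;R)$ is stable at each prime $\frakp$ for which $R_\frakp$ contains $\QQ$.

\item There is an open set $U\subseteq\Spec R$ such that $U\cap\Ass H^k_\fraka(R)$ is finite, and $U$ contains each prime $\frakp$ for which $R_\frakp$ contains a field or has monomial ramification.

\item The set $\Ass H^k_\fraka(R[1/n])$ is finite for some positive integer $n$, and only finitely many prime integers are zerodivisors on $H^k_\fraka(R)$.
\end{enumerate}
\end{theorem}

We first establish stability for two classes of finitely generated algebras, and then show that it passes to limits.

\begin{proposition}
\label{prop:zero}
Let $S$ be a smooth $\ZZ$-algebra, $\bsf$ a sequence in $S$, and $\frakp$ a prime with $\frakp\cap\ZZ=0$. Then $N=N(\bsf;S)$ is stable at $\frakp$.
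\end{proposition}

\begin{proof}
We may invert elements outside $\frakp$. Local cohomology modules of a smooth $\ZZ$-algebra have finitely many associated primes by~\cite[Theorem~1.2]{BBLSZ}, so $\Ass N$ is finite by~\eqref{eq:ass}. We may thus assume that all associated primes of $S$, $N$, and $G=G(\bsf;S)$ lie in $\frakp$, that $G$ has projective dimension at most $\height\frakp$, and that $(S/\frakp)\otimes\QQ$ is smooth over $\QQ$. We claim that
\begin{equation}
\label{eq:weak}
t(\frakq,N)\ \le\ \height\frakp\qquad\text{for general }\frakq\in V(\frakp)\,.
\end{equation}

Suppose $\frakq$ contains a prime integer $p$. Since $p$ is a nonzerodivisor on $S$, $N$, and $G$, formulas~\eqref{eq:base} and~\eqref{eq:frobenius} give
\[
t(\frakq,N)\ =\ t(\frakq/pS,\,N/pN)\ \le\ t(\frakq/pS,\,G/pG)\ =\ t(\frakq,G)\ \le\ \height\frakp\,.
\]

For the other primes we use standard facts on $\calD$-modules over smooth varieties: localizations of the structure sheaf at an element are holonomic, holonomicity is preserved by quotients and derived inverse images, and a holonomic module is a vector bundle on a dense open set. See~\cite[Chapter~3]{HTT}; the statements descend from $\CC$ to $\QQ$, as characteristic varieties commute with extension of scalars. Thus $N\otimes\QQ$ is holonomic, and the modules $\Tor_i^S(S/\frakp,N)\otimes\QQ$ are holonomic over $(S/\frakp)\otimes\QQ$. They vanish for $i>\height\frakp$, and become flat after inverting a single element $g\notin\frakp$. For $\frakq\in V(\frakp)$ with $g\notin\frakq$ and $\frakq\cap\ZZ=0$, it follows that
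\[
\Tor_i^S(\kappa(\frakq),N)\ \cong\ \kappa(\frakq)\otimes_{S/\frakp}\Tor_i^S(S/\frakp,N)\ =\ 0\qquad\text{for }i>\height\frakp\,.
\]
This proves~\eqref{eq:weak}.

We now use induction on $\height\frakp$. If $\height\frakp=0$ or $\frakp\in\Ass N$, then $t(\frakp,N)=\height\frakp$, and~\eqref{eq:weak} is the assertion. Otherwise, prime avoidance gives an element $h\in\frakp$, not in $\frakp^2S_\frakp$, that is a nonzerodivisor on $S$ and on $N$. The ring $S/hS$ is smooth over $\ZZ$ in a neighborhood of $\frakp$, and $N/hN=N(\bsf;S/hS)$ is stable at $\frakp/hS$ by induction. Finally, $t(\frakq,N)=t(\frakq/hS,N/hN)$ for all $\frakq\in V(\frakp)$ by~\eqref{eq:base}.
\end{proof}

In~\cite{BBLSZ}, smoothness is used to lift every differential operator from the special fiber. In the monomial case we lift only the projections onto $q$-components, which suffices by Lemma~\ref{lemma:homogeneous}.

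Let $(V,\pi V)$ be a discrete valuation ring of mixed characteristic $p$, and write $X^a=X_1^{a_1}\cdots X_r^{a_r}$, where $r$ and the $a_i$ are positive. The ring $V[X_1,\dots,X_r]/(\pi-X^a)$ is regular: its generic fiber is smooth, while a prime containing $\pi$ contains some $X_i$, and the quotient by the nonzerodivisor $X_i$ is a polynomial ring over $V/\pi V$.

\begin{proposition}
\label{prop:monomial}
Assume that $\FF=V/\pi V$ is finite. Let $S$ be a smooth algebra over $V[X_1,\dots,X_r]/(\pi-X^a)$, and $\bsf$ a sequence in $S$. Then $N=N(\bsf;S)$ is stable at each prime $\frakp$ containing $\pi$.
\end{proposition}

\begin{proof}
We may assume that $X_1\in\frakp$. After inverting an element outside $\frakp$, we may also assume that $S$ is \'etale over
\[
S_0\ =\ V[X_1,\dots,X_n]/(\pi-X^a)
\]
for some $n\ge r$, and that $A=S/X_1S$ is a domain. Then $A$ is \'etale over $\FF[X_2,\dots,X_n]$, and \S\ref{subsection:homogeneous} applies to it.

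Let $Z$ be the module of cocycles in $C^{k-1}(\bsf;S)$, and $\overline Z$ its image in $C^{k-1}(\bsf;A)$. In the exact sequence
\[
0\to C^{k-1}(\bsf;S)/Z\to C^k(\bsf;S)\to N\to0\,,
\]
the element $X_1$ is a nonzerodivisor on the first two terms. Hence $A\Lotimes_SN$ is represented by the complex
\begin{equation}
\label{eq:complex}
M\ =\ \big(C^{k-1}(\bsf;A)/\overline Z\to C^k(\bsf;A)\big)
\end{equation}
in degrees $-1$ and $0$. By~\eqref{eq:base}, it suffices to prove that $M$ is stable at $\frakp A$.

We claim that $\overline Z$ is homogeneous. Put $a_i=0$ for $i>r$, and grade $S_0$ by $\ZZ^{n-1}$, with $V$ in degree zero and
\[
\deg X^\alpha\ =\ (a_1\alpha_i-a_i\alpha_1)_{i=2,\dots,n}\,;
\]
this is possible since $X^a$ has degree zero. For an integer-valued polynomial $\theta$ on $\ZZ^{n-1}$, let $\delta_\theta$ act on the elements of degree $\gamma$ as multiplication by $\theta(\gamma)$. If $s\in S_0$ has degree $\sigma$, then $\delta_\theta\circ s=s\circ\delta_{\theta'}$, where $\theta'(\gamma)=\theta(\gamma+\sigma)$. Since $\theta'-\theta$ has lower degree than $\theta$, induction shows that $\delta_\theta$ is a $V$-linear differential operator. It extends uniquely to $S$ and to its localizations, so it acts on $C^\bullet(\bsf;S)$ and preserves $Z$. By uniqueness of extensions, the identity $\delta_\theta\circ X_1=X_1\circ\delta_{\theta'}$ persists. Hence $\delta_\theta$ induces a differential operator on $C^\bullet(\bsf;A)$ that preserves $\overline Z$.

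Given $q=p^e$ and $b=(b_2,\dots,b_n)$, let $q'$ be the product of $q$ and the largest power of $p$ dividing $a_1$, and take
\[
\theta(\gamma)\ =\ \prod_{i=2}^n\binom{\gamma_i-a_1b_i-1}{q'-1}\,.
\]
By Lucas's theorem, $\binom{u-1}{q'-1}$ is congruent modulo $p$ to $1$ if $q'$ divides the integer $u$, and to $0$ otherwise. On $\FF[X_2,\dots,X_n]$, the operator $\delta_\theta$ therefore fixes the monomials $X^\beta$ with $\beta\equiv b$ modulo $q$, and kills the others. Projection onto the $q$-component of degree $b$ is a differential operator on $A$ and its localizations, being linear over $q$-th powers, and it has the same effect on these monomials. By uniqueness it is the operator induced by $\delta_\theta$. This proves the claim.

Thus $M$ is a complex of homogeneous subquotients whose differential preserves all the gradings. The same is true of its tensor product with the \v Cech complex on generators of $\frakp A$. Each $H^j_{\frakp A}(M)$ is consequently a homogeneous subquotient, and Lemmas~\ref{lemma:homogeneous} and~\ref{lemma:dominated} complete the proof.
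\end{proof}

A homomorphism of Noetherian rings is \emph{regular} if it is flat with geometrically regular fibers. Popescu's theorem~\cite{Po,Sw} says that the target is then a direct limit of smooth algebras over the source.

\begin{proposition}
\label{prop:limit}
Let $B$ be a regular ring of finite dimension, $R$ a regular ring that is a $B$-algebra, and $\frakp$ a prime of $R$ such that the homomorphism $B\to R_\frakp$ is regular. Assume that, for every smooth $B$-algebra $S$ and sequence $\bsg$ in $S$, the module $N(\bsg;S)$ is stable at each prime of $S$ whose contraction to $B$ lies in that of $\frakp$.

Then, for each sequence $\bsf$ in $R$, the module $N(\bsf;R)$ is stable at $\frakp$, and $\Ass N(\bsf;R_h)$ is finite for some $h\notin\frakp$.
\end{proposition}

\begin{proof}
Write $T=R_\frakp$ as a direct limit of smooth $B$-algebras $S_\lambda^\circ$; we may assume that $\bsf$ lifts compatibly to all of them. Let $S_\lambda$ be the localization of $S^\circ_\lambda$ at the contraction of the maximal ideal of $T$. Then $T$ is the direct limit of the regular local rings $S_\lambda$ along local homomorphisms. Set
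\[
N_\lambda\ =\ N(\bsf;S_\lambda)\qquad\text{and}\qquad\frakc_{j,\lambda}\ =\ \frakc_j(N_\lambda)\,.
\]
By hypothesis, $N_\lambda$ is stable at every prime of $S_\lambda$.

\emph{Step 1. If $\frakc$ is an ideal of $S_\lambda$ with $\height\frakc T\ge j$, then $\height\frakc S_\mu\ge j$ for all large $\mu$.}

We may assume that $\frakc$ is proper. Choose a system of parameters $g_1,\dots,g_d$ of $T$ with $g_1,\dots,g_j\in\frakc T$, and a regular system of parameters $z_1,\dots,z_d$. For large $\mu$ these lift to $S_\mu$ in such a way that $g_1,\dots,g_j\in\frakc S_\mu$ and each $z_i$ lies in the radical of $(g_1,\dots,g_d)S_\mu$. The $z_i$ are linearly independent modulo the square of the maximal ideal of $S_\mu$, because this holds in $T$. They therefore generate an ideal of height $d$. It follows that $g_1,\dots,g_d$ is a regular sequence in $S_\mu$, which proves the assertion.

\emph{Step 2. For each $c\ge0$, and all large $\lambda$, one has $\height\frakc_{j,\lambda}T\ge j$ for $1\le j\le c$.}

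This is vacuous for $c=0$. Assume it for $c$, and fix one $\lambda$ for which the inequalities hold. We must show that $\height\frakc_{c+1,\mu}T\ge c+1$ for all large $\mu$. Set $\frakc=\frakc_{c+1,\lambda}$, and note that $\height\frakc T\ge c$.

By Step~1, for large $\mu$ we have $\height\frakc_{j,\lambda}S_\mu\ge j$ for $j\le c$. If $\frakq$ is a prime of $S_\mu$ not containing $\frakc S_\mu$, then Lemma~\ref{lemma:acyclic} applies to $S_\lambda\to(S_\mu)_\frakq$, and yields
\begin{equation}
\label{eq:away}
\Tor_i^{S_\lambda}(S_\mu,N_\lambda)_\frakq\ =\ 0\quad\text{for }i>0\,,\qquad\text{and}\qquad t(\frakq,N_\mu)\ \le\ c\,.
\end{equation}
In particular $\frakc S_\mu\subseteq\frakc_{c+1,\mu}$. A prime of $T$ of height at most $c$ that contains $\frakc_{c+1,\mu}T$ is thus one of the finitely many minimal primes of $\frakc T$ of height $c$. Fix such a minimal prime $\frakr$. It suffices to show that $\frakc_{c+1,\mu}T\nsubseteq\frakr$ for all large $\mu$.

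Let $B'$ and $S'_\mu$ be the localizations of $B$ and $S_\mu$ at the contractions of $\frakr$, so that $T_\frakr$ is the direct limit of the $S'_\mu$. Let $\frakm$ be the maximal ideal of $S'_\lambda$. As $B'\to T_\frakr$ is flat with regular closed fiber, a regular system of parameters of $B'$ extends to a regular system of parameters $\bsx=x_1,\dots,x_c$ of $T_\frakr$. We have $\frakm T_\frakr\subseteq\bsx T_\frakr=\rad(\frakc T_\frakr)$. For large $\mu$, we may hence lift $\bsx$ to a sequence in $S'_\mu$, still beginning with the parameters of $B'$, such that
\[
\frakm S'_\mu\ \subseteq\ \bsx S'_\mu\ \subseteq\ \rad(\frakc S'_\mu)\,.
\]
As in Step~1, $\bsx$ is part of a regular system of parameters of $S'_\mu$. The second inclusion shows that~\eqref{eq:away} holds at each prime of $S'_\mu$ outside $V(\bsx)$. Therefore Lemma~\ref{lemma:key} applies to $B'\to S'_\lambda\to S'_\mu$, and shows that $t(\frakq,N(\bsf;S'_\mu))\le c$ on $V(\bsx)$ as well. So $\frakc_{c+1}(N(\bsf;S'_\mu))$ is the unit ideal. By Lemma~\ref{lemma:localize}, $\frakc_{c+1,\mu}S'_\mu=S'_\mu$, which completes the induction.

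\emph{Step 3.} Take $c=\dim T+1$ in Step~2. For a suitable $\lambda$ we get $\frakc_{c,\lambda}T=T$, and $\height\frakc_{j,\lambda}T\ge j$ for all $j\ge1$. Put $S=S_\lambda^\circ$ and $N=N(\bsf;S)$. Lemma~\ref{lemma:localize} gives $\frakc_j(N)T=\frakc_{j,\lambda}T$.

Since $S$ is finitely presented over $B$, the map $S\to T$ factors through a map $\phi\colon S\to R_h$ taking $\bsf$ to $\bsf$, for some $h\notin\frakp$. Only finitely many of the ideals $\frakc_j(N)R_h$ are proper. After replacing $h$ by a multiple, all their minimal primes are contained in $\frakp R_h$, and so $\height\frakc_j(N)R_h\ge j$ for all $j$. By Lemma~\ref{lemma:acyclic}, the module $N(\bsf;R_h)$ has finitely many associated primes, and
\[
t(\frakq,N(\bsf;R_h))\ =\ t(\phi^{-1}(\frakq),N)\qquad\text{for all }\frakq\in\Spec R_h\,.
\]
Stability at $\frakp$ now follows from the stability of $N$ at $\phi^{-1}(\frakp R_h)$.
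\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:local}]
(1) If $R_\frakp$ contains $\QQ$, then $\ZZ\to R_\frakp$ is a regular homomorphism. By Proposition~\ref{prop:zero}, we may apply Proposition~\ref{prop:limit} with $B=\ZZ$.

(2) Let $U$ be the union of all open sets that contain only finitely many associated primes of $H^k_\fraka(R)$. As $\Spec R$ is Noetherian, $U$ is a finite union of such sets, so $U\cap\Ass H^k_\fraka(R)$ is finite. If $R_\frakp$ contains $\QQ$, then $\frakp\in U$ by the application of Proposition~\ref{prop:limit} just made, together with~\eqref{eq:ass}. If $R_\frakp$ has prime characteristic, then so does $R_h$ for some $h\notin\frakp$, and $\frakp\in U$ by~\cite{HS}, or by~\eqref{eq:frobenius}.

Suppose $R_\frakp$ has monomial ramification. There is then an \'etale $R$-algebra $R'$, with a prime $\frakp'$ over $\frakp$, such that $p=x_1^{a_1}\cdots x_r^{a_r}$ in $R'$, where $x_1,\dots,x_r$ is part of a regular system of parameters of $R'_{\frakp'}$. Let $m$ be the part of $a_1$ prime to $p$; we may assume that $m$ is a unit in $R'$. Sending $X_i$ to $x_i$ makes $R'$ an algebra over
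\[
B\ =\ \ZZ[1/m][X_1,\dots,X_r]/(p-X^a)\,.
\]
The ring $B$ is regular: we have seen this at the primes containing $p$, and $B[1/p]$ is smooth over $\ZZ$. The prime $\frakp'$ contracts to $\frakb=(X_1,\dots,X_r)$, and the $X_i$ form a regular system of parameters of $B_\frakb$. Hence $B_\frakb\to R'_{\frakp'}$ is flat, and its closed fiber is regular, so geometrically regular over the perfect field $\FF_p$. By a theorem of Andr\'e~\cite{Andre}, a flat local homomorphism of Noetherian local rings with excellent source and geometrically regular closed fiber is regular. Thus $B\to R'_{\frakp'}$ is regular.

Let $S$ be a smooth $B$-algebra, and $\frakq$ a prime of $S$ that contracts into $\frakb$. Either $S_\frakq$ contains $\QQ$, or $p\in\frakq$. Each $N(\bsg;S)$ is stable at $\frakq$, by~(1) in the first case, and by Proposition~\ref{prop:monomial} for $S\otimes\ZZ_{(p)}$ in the second. Proposition~\ref{prop:limit} and~\eqref{eq:ass} now provide $h\notin\frakp'$ such that $\Ass H^k_\fraka(R'_h)$ is finite. The image of $\Spec R'_h$ in $\Spec R$ is an open neighborhood of $\frakp$. By flatness, each associated prime of $H^k_\fraka(R)$ in this neighborhood is the contraction of an associated prime of $H^k_\fraka(R'_h)$. Hence $\frakp\in U$.

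(3) The complement of $U$ is a closed set disjoint from $\Spec(R\otimes\QQ)$, so its defining ideal contains a positive integer $n$. Then $\Spec R[1/n]\subseteq U$. A prime integer that is a zerodivisor on $H^k_\fraka(R)$, and does not divide $n$, lies in one of the finitely many associated primes in $U$; each of these contains at most one prime integer.
\end{proof}

The following examples illustrate the range of the theorem.

\begin{example}
Let $m$ be a positive squarefree integer, and set
\[
R\ =\ \ZZ[x_1,\dots,x_d]/(m-x_1\cdots x_r)\,,\qquad 2\le r\le d\,.
\]
This ring is regular, and $R[1/m]$ is smooth over $\ZZ$. For $p$ dividing $m$, it has semistable reduction and is ramified at $(p,x_1,\dots,x_d)$. By Theorem~\ref{theorem:main}, every module $H^k_\fraka(R)$ has finitely many associated primes. The same holds for $\ZZ_p[[x_1,\dots,x_d]]/(p-x_1^{a_1}\cdots x_r^{a_r})$ with any positive exponents, including multiples of $p$.
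\end{example}

\begin{example}
Ma~\cite{Ma} constructs an ideal $\fraka$ in the regular local ring
\[
R\ =\ \ZZ_2[[x_1,\dots,x_6,y_1,\dots,y_6]]\big/\big(2+y_1^2y_3^2y_6+y_1y_2y_3y_4y_5+y_2^2y_4^2y_6\big)
\]
for which $\Ass H^6_\fraka(R)$ is infinite. So the open set $U$ in Theorem~\ref{theorem:local} cannot always be $\Spec R$. If any two of the three monomials are deleted from the equation, the resulting ring has monomial ramification, and satisfies Conjecture~\ref{conjecture}.
\end{example}

\section{Algebras over a Dedekind domain}
\label{section:dedekind}

The prime integer $p$ may be replaced by a uniformizer of a base ring, however ramified that ring is. When there is no further ramification, the residue field of the base can be arbitrary; this requires the following counterpart of Proposition~\ref{prop:monomial}.

\begin{proposition}
\label{prop:dvr}
Let $(V,\pi V)$ be a discrete valuation ring of mixed characteristic, $S$ a smooth $V$-algebra, and $\bsf$ a sequence in $S$. Then $N(\bsf;S)$ is stable at each prime $\frakp$ containing~$\pi$.
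\end{proposition}

\begin{proof}
Set $\FF=V/\pi V$ and $A=S/\pi S$; we may assume that $A$ is a domain. As before, it suffices to show that the complex $M$ of~\eqref{eq:complex} is stable at $\frakp A$. Rings of differential operators of smooth algebras commute with base change~\cite[Lemma~2.1]{BBLSZ}, so each $\FF$-linear differential operator on $A$ lifts to $S$, and hence preserves $\overline Z$. Extension of scalars to the perfect closure of $\FF$ retains this property of $\overline Z$. It does not affect stability, by~\eqref{eq:base}, as it induces a homeomorphism of spectra. We may thus assume that $A$ is smooth over a perfect field. With $\calD$ its ring of differential operators, each $H^j_{\frakp A}(M)$ is a $\calD$-module subquotient of some $A_g^{\oplus m}$. By Lemma~\ref{lemma:dominated}, it is enough to show that such subquotients are dominated.

The module $A_g$ is an $\calF$-finite $\calF$-module in the sense of~\cite{Ly2}, and has finite length over $\calD$ by~\cite[Corollary~5.10]{Ly2}. The Frobenius functor $F$ is an autoequivalence of the category of $\calD$-modules, and the structural isomorphism $A_g\to F(A_g)$ is $\calD$-linear; see~\cite{ABL}. The terms of the socle filtration of the $\calD$-module $A_g$ are therefore $\calF$-submodules. The successive quotients are $\calF$-finite by~\cite[Theorem~2.8]{Ly2}. Each is thus a direct limit of modules $F^e(G)$ with $G$ finitely generated, and so is dominated. Every $\calD$-module composition factor of $A_g$ is a direct summand of one of these quotients. A subquotient of $A_g^{\oplus m}$ is an iterated extension of finitely many such factors, and hence is dominated.
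\end{proof}

\begin{theorem}
\label{theorem:dedekind}
Let $\calO$ be a Dedekind domain of characteristic zero, and $R$ a regular ring that is a flat $\calO$-algebra. Suppose that for each maximal ideal $\frakm$ of $R$ of positive residue characteristic, with contraction $\frakp$ in $\calO$, one of the following holds:
\begin{enumerate}[\quad\rm(1)]
\item $R_\frakm/\frakp R_\frakm$ is geometrically regular over $\calO/\frakp$;

\item $\calO/\frakp$ is finite, and some uniformizer $\pi$ of $\calO_\frakp$ is a monomial in a regular system of parameters of the strict henselization of $R_\frakm$.
\end{enumerate}
Then $\Ass H^k_\fraka(R)$ is finite for each ideal $\fraka$ and integer $k$.
\end{theorem}

\begin{proof}
We show that each maximal ideal $\frakm$ lies in the open set $U$ from the proof of Theorem~\ref{theorem:local}; this is already known when the residue characteristic is zero.

In case~(1), the homomorphism $\calO\to R_\frakm$ is regular, and we take $B=\calO$. In case~(2), write $\pi=x_1^{a_1}\cdots x_r^{a_r}$. Choose $s\in\calO\smallsetminus\frakp$ such that $\pi$ lies in $\calO_s$ and generates $\frakp\calO_s$, and $a_1$ is a unit in $\calO_s[1/\pi]$. Take
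\[
B\ =\ \calO_s[X_1,\dots,X_r]/(\pi-X^a)\,.
\]
This ring is regular, and it is excellent since $\calO$ has characteristic zero. As in the proof of Theorem~\ref{theorem:local}, we may replace $R$ by an \'etale neighborhood of $\frakm$ that is a $B$-algebra, and the map from $B$ to the local ring at the chosen point is regular by Andr\'e's theorem.

In either case, the primes of a smooth $B$-algebra that occur in the hypothesis of Proposition~\ref{prop:limit} contract to $0$ or to $\frakp$ in $\calO$. Stability holds at those over $0$ by Theorem~\ref{theorem:local}~(1). It holds at those over $\frakp$ by Proposition~\ref{prop:dvr} in case~(1), and by Proposition~\ref{prop:monomial} in case~(2), with $V=\calO_\frakp$. Proposition~\ref{prop:limit} now gives $\frakm\in U$.
\end{proof}

Case~(1) includes the smooth algebras and power series rings of~\cite[\S4]{BBLSZ}. Murayama's theorem is also stated over a Dedekind base, and under its finiteness hypotheses it asks only that the fibers be regular. For perfect residue fields that is condition~(1); for imperfect residue fields, Theorem~\ref{theorem:dedekind} does not cover all regular fibers.

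\end{document}
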